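\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sK}{\mathcal K}
\newcommand{\rk}{\mathcal R_{\mathcal K}}
\newcommand{\RA}{\mathit{RA}}
\newcommand{\RC}{\mathit{RC}}
\newcommand{\bg}{{\boldsymbol g}}
\newcommand{\bh}{{\boldsymbol h}}
\newcommand{\bG}{{\boldsymbol G}}
\newcommand{\bT}{{\boldsymbol T}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Relations in commutator subgroups]{Relations in the commutator subgroups of right-angled Artin and Coxeter groups}
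\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 20F05, 20F55, 57M07}
\keywords{Right-angled Artin group, Coxeter group, commutator subgroup, polyhedral product, Eilenberg--Ganea problem}

\begin{abstract}
We complete the Panov--Veryovkin generators of the commutator subgroup of a right-angled Artin or Coxeter group to a presentation, improving the known bound on the number of relations. We prove that a Coxeter group with a two-dimensional acyclic nerve has a subgroup of finite index with a finite two-dimensional classifying space. For Bestvina's example, built on the spine of the Poincar\'e sphere, every torsion-free subgroup has geometric dimension at most two, so none of them is a counterexample to the Eilenberg--Ganea conjecture. For right-angled Coxeter groups with finely triangulated acyclic two-dimensional nerves we obtain an aspherical presentation of the commutator subgroup with the least possible numbers of generators and relations.
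\end{abstract}

\maketitle

\section{Introduction}
A flag simplicial complex $\sK$ on $m$ vertices defines a \emph{right-angled Artin group} $\RA_\sK$, with a generator for each vertex and a commutation relation for each edge. Making the generators involutions gives the \emph{right-angled Coxeter group} $\RC_\sK$. Both are \emph{graph products} $\bG^\sK$ of a sequence of groups $\bG=(G_1,\ldots,G_m)$. In both cases the commutator subgroup is the kernel $G(\sK)$ of the projection $\bG^\sK\to G_1\times\cdots\times G_m$.

The classifying space of $G(\sK)$ is a polyhedral product. Using it, Panov and Veryovkin~\cite{pv16,pv19} found a minimal generating set of $G(\sK)$, which consists of nested commutators and is a basis of the first homology group. Relations were studied by Vylegzhanin~\cite{vyl}, who developed an approach of Li Cai and used different generators. For finite $G_k$ he showed that the least number of relations lies between $M^-=\rank H_2(G(\sK))$ and a number $M^+$, a sum of ranks of fundamental groups of full subcomplexes of~$\sK$. The two bounds agree when these fundamental groups are free or free abelian.

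They disagree when $\sK$ is two-dimensional and acyclic but not simply connected, and here the question meets the Eilenberg--Ganea problem. Bestvina~\cite{bes} showed that the torsion-free subgroups of finite index in $\RC_\sK$ then have cohomological dimension~$2$. They became standard candidates for groups of geometric dimension~$3$, see~\cite[\S8.5]{dav} and~\cite{cri}. Brady, Leary and Nucinkis~\cite{bln} proved that the classifying space for proper actions of $\RC_\sK$ does need dimension~$3$ when $\pi_1(\sK)$ is finite and nontrivial. A finitely generated counterexample to the Eilenberg--Ganea conjecture has recently been announced~\cite{oai}. As far as we know, the geometric dimension of Bestvina's groups has remained undetermined.

In this paper we lower the upper bound, and show that the lower bound is attained in new cases, including acyclic ones. In particular, Bestvina's Coxeter groups virtually have geometric dimension~$2$.

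Section~\ref{secprelim} contains the background. In Section~\ref{secartin} we present $\RA'_\sK$, and any $G(\sK)$, on the Panov--Veryovkin generators. The ranks in $M^+$ are replaced by numbers of normal generators, and the result is optimal for all flag subcomplexes of the $3$-sphere. From Section~\ref{secdim} on we assume that $\dim\sK\le2$ and $H^2(\sK;\Z)=0$. We prove there that $\RC_\sK$ always has a subgroup of finite index with a finite two-dimensional classifying space. If $\sK$ is any flag triangulation of the $2$-skeleton of the Poincar\'e dodecahedral space, then all torsion-free subgroups have geometric dimension at most~$2$. In Section~\ref{secmin} we show that $\RC'_\sK$ has an aspherical presentation with the Panov--Veryovkin generators and exactly $M^-$ relations, once the triangulation is fine enough in an explicit sense. Section~\ref{secgp} treats other vertex groups.

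We do not prove that $M^-$ relations suffice for all $\sK$ and all finite $G_k$. The cases left open are described at the end.

\section{Preliminaries}\label{secprelim}
Throughout, $\sK$ is a flag complex with vertex set $[m]=\{1,\ldots,m\}$, and $\sK_J$ is its full subcomplex on $J\subset[m]$. Homology has integer coefficients, $b_p$ denotes Betti numbers, and $\rank$ is the least number of generators. We write $(g,h)=g^{-1}h^{-1}gh$.

The graph product $\bG^\sK$ is the quotient of $G_1\star\cdots\star G_m$ in which $G_i$ and $G_j$ commute for every edge $\{i,j\}\in\sK$. It is $\RA_\sK$ when all $G_k=\Z$, and $\RC_\sK$ when all $G_k=\Z/2$. Set $G(\sK)=\Ker(\bG^\sK\to\prod G_k)$. For $\bg=(g_1,\ldots,g_m)\in\prod G_k$ let $\supp\bg=\{k\colon g_k\ne1\}$ and $\sK_\bg=\sK_{\supp\bg}$. We write $\bh\le\bg$ if $h_k\in\{1,g_k\}$ for all~$k$.

\begin{definition}
Let $j=\max\supp\bg$, let $i$ be the smallest vertex of a component of $\sK_\bg$ not containing~$j$, and let $k_1<\cdots<k_l$ be the other elements of $\supp\bg$. We call
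\[
  \gamma_i(\bg)=(g_{k_1},(g_{k_2},\ldots,(g_{k_l},(g_j,g_i))\ldots))
\]
a \emph{standard commutator}.
\end{definition}

By~\cite[Theorems~4.1 and~5.2]{pv19}, the standard commutators form a minimal generating set of $G(\sK)$.

Choose contractible cell complexes $T_k$ containing $G_k$ as a set of vertices, and form the \emph{polyhedral product}
\[
  (\bT,\bG)^\sK=\bigcup_{I\in\sK}\Bigl(\prod_{k\in I}T_k\times\prod_{k\notin I}G_k\Bigr).
\]
Its homotopy type does not depend on the choice of the~$T_k$.

\begin{theorem}[{\cite[Theorem~3.2]{pv16}, \cite[Theorem~2.21]{bbcg}}]\label{model}
The complex $(\bT,\bG)^\sK$ is a classifying space for $G(\sK)$, and
\[
  H_p(G(\sK))\cong\bigoplus_{\bg\in\prod G_k}\widetilde H_{p-1}(\sK_\bg).
\]
\end{theorem}

Here a word $h_1\cdots h_n\in G(\sK)$ with letters in the groups $G_k$ corresponds to the loop through the vertices $1,h_1,h_1h_2,\ldots$, each step being made in one factor~$T_k$.

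For finite $G_k$ we denote by $N$ the number of standard commutators, so that $H_1(G(\sK))\cong\Z^N$, and we put $M^-=\rank\bigoplus_\bg H_1(\sK_\bg)$. The second homology of a group is a quotient of that of any presentation complex. Hence every presentation of $G(\sK)$ with $n$ generators and $r$ relations satisfies
\begin{equation}\label{lower}
  n\ge N,\qquad r-n\ge M^--N,\qquad r\ge M^-,
\end{equation}
see~\cite[Theorem~1.2]{vyl}.

\begin{example}\label{exdavis}\

\textbf{1.} For $G_k=\Z/2$ and $T_k=[0,1]$ we get the \emph{real moment-angle complex} $\rk\subset[0,1]^m$, a classifying space for~$\RC'_\sK$.

\textbf{2.} Let $W=\RC_\sK$, and let $W_J$ be the subgroup generated by the $g_k$ with $k\in J$. The universal cover $\Sigma$ of $\rk$ is the \emph{Davis complex}~\cite{dav}. It has vertex set $W$ and a cube for each coset $wW_I$ with $I\in\sK$. A torsion-free subgroup $H\subset W$ acts freely on $\Sigma$, so $H\backslash\Sigma$ is a classifying space for~$H$. Each $W_I$ with $I\in\sK$ acts freely on the vertex set $H\backslash W$ from the right, and its orbits correspond to the cubes \emph{of type}~$I$. These cubes are embedded, and the link of every vertex is~$\sK$. A square of type $\varepsilon$ is a face of exactly one cube of type $\tau$ for each triangle $\tau\supset\varepsilon$, and of no other $3$-cube.
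\end{example}

\section{Relations in the commutator subgroup of a right-angled Artin group}\label{secartin}
For a complex $L$, let $\Pi(L)$ be the free product of the fundamental groups of its components. Let $w(L)$ be the least number of elements generating $\Pi(L)$ as a normal subgroup. Then $b_1(L)\le w(L)\le\rank\Pi(L)$. The presentation in~\cite[Theorem~1.1]{vyl} has $\rank\Pi(\sK_\bg)$ relations for each~$\bg$.

\begin{theorem}\label{weight}
Let $\sK$ be a flag complex and $G_1,\ldots,G_m$ arbitrary groups.
\begin{itemize}
\item[(a)] The group $G(\sK)$ has a presentation on the standard commutators with $w(\sK_\bg)$ relations for each $\bg\in\prod G_k$. These relations are words in the $\gamma_i(\bh)$ with $\bh<\bg$, and their form depends only on $\supp\bg$.
\item[(b)] Suppose that $w(\sK_J)=b_1(\sK_J)$ for all $J$. Then none of these relations follows from the others. If the $G_k$ are finite, no presentation of $G(\sK)$ has fewer relations.
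\item[(c)] The hypothesis of \textup{(b)} holds if $\sK$ is a subcomplex of a triangulation of~$S^3$.
\end{itemize}
\end{theorem}

Thus $\RA'_\sK$ is defined by $\sum_Jw(\sK_J)$ families of relations, each parametrised by nonzero exponents of the generators. The proof adds vertices one at a time and applies van Kampen's theorem, in the spirit of~\cite{bb} and~\cite{vyl}. Part~(b) of the next lemma is needed in Section~\ref{secmin}.

\begin{lemma}\label{attach}
Let $A$ be a connected pointed complex, $L$ a finite complex with components $L_0,\ldots,L_b$ and vertices $p_\alpha\in L_\alpha$, and $B$ a point or a circle. Let $Z=A\cup(L\times[0,1])\cup B$ be the double mapping cylinder of maps $\varphi\colon L\to A$ and $f\colon L\to B$, where $f$ sends all $p_\alpha$ to one point. For $\alpha=1,\ldots,b$, let $\gamma_\alpha$ be a based loop which leaves $A$ exactly once, along the segments over $p_0$ and $p_\alpha$ in either order. Then $\pi_1(Z)$ is a quotient of $\pi_1(A)\star F(\gamma_1,\ldots,\gamma_b)$, and the following hold.
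\begin{itemize}
\item[(a)] If $B$ is a point, the kernel is normally generated by the images of the groups $\pi_1(L_\alpha)$ in $\pi_1(A)$.
\item[(b)] If $B$ is a circle, $L$ is a graph and $f_*\colon\pi_1(L_\alpha)\to\Z$ is onto for some $\alpha$, the kernel is normally generated by $b_1(L)-1$ elements.
\end{itemize}
\end{lemma}

\begin{proof}
By van Kampen's theorem, $\pi_1(Z)$ is the quotient of $\pi_1(A)\star\pi_1(B)\star F(t_1,\ldots,t_b)$ by the relations $\varphi_*(\lambda)=t_\alpha f_*(\lambda)t_\alpha^{-1}$. Here $t_0=1$, and $\lambda$ runs over generators of $\pi_1(L_\alpha,p_\alpha)$. We have $\gamma_\alpha=ut_\alpha^{\pm1}v$ with $u,v\in\pi_1(A)$, so $\gamma_\alpha$ can replace~$t_\alpha$. This proves~(a). In~(b), choose free bases of the groups $\pi_1(L_\alpha)$ so that one basis element maps to a generator of~$\pi_1(B)$. Nielsen transformations achieve this. The corresponding relation then eliminates that generator.
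\end{proof}

\begin{proof}[Proof of Theorem~\ref{weight}]
(a) Let $T_k$ be the tree with vertex set $G_k$ in which $1$ is joined to all other vertices, and let $X=(\bT,\bG)^\sK$. We give the vertex $\bg^{-1}$ of $X$ the label~$\bg$. Every cube of $X$ has a largest vertex, and the cubes with largest vertex $\bg$ correspond to the simplices of $\sK_\bg$. Their union is a cone with apex $\bg$ over a copy of~$\sK_\bg$.

The loop $\gamma_i(\bg)$ visits only vertices $\bh\le\bg$. It passes through $\bg$ exactly once, along the edges of directions $i$ and $j=\max\supp\bg$. This is clear for $(g_j,g_i)$, and follows in general by induction on the length. Indeed, the loop $(g_k,\gamma)=g_k^{-1}\gamma^{-1}g_k\gamma$ makes a step in direction $k$, runs backwards along a translate of $\gamma$, steps back, and runs along~$\gamma$.

For a finite downward closed set $U\subset\prod G_k$, let $X_U$ be the union of the cubes with vertices in $U$. We prove by induction on $|U|$ that $\pi_1(X_U)$ is presented by the generators and relations belonging to the elements of~$U$. The case $U=\{1\}$ is trivial. Otherwise let $\bg$ be maximal in $U$, and let $D=\{\bh\colon\bh<\bg\}$. Then $X_U$ is obtained from $X_{U\setminus\{\bg\}}$ by attaching a cone along $\sK_\bg\subset X_D$. Paths in $X_D$ from the base point to the components of $\sK_\bg$ define a homomorphism $\Pi(\sK_\bg)\to\pi_1(X_D)$. Take $w(\sK_\bg)$ normal generators of $\Pi(\sK_\bg)$, and write their images as words in the standard commutators generating $\pi_1(X_D)$. By Lemma~\ref{attach}\,(a), attaching the cone adds the generators $\gamma_i(\bg)$ and these relations.

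The complex $X_{D\cup\{\bg\}}$ and its commutator loops depend, up to isomorphism, only on $\supp\bg$. So the words can be chosen once for each support. Passing to the direct limit over $U$ proves~(a).

(b) For finite $G_k$ the number of relations is $\sum_\bg b_1(\sK_\bg)\le M^-$, so it is minimal by~\eqref{lower}. In general, a redundant relation follows from finitely many others. It is then redundant in the presentation of $\pi_1(X_U)$ for some $U=\prod A_k$ with finite sets $1\in A_k\subset G_k$. But $X_U$ is the complex $X$ for groups of orders $|A_k|$, which contradicts the finite case.

(c) Let $E$ be a regular neighbourhood in $S^3$ of a component of $\sK_J$. By Fox's theorem~\cite{fox}, a compact connected $3$-dimensional submanifold of $S^3$ is homeomorphic to the exterior of a union of disjoint handlebodies in~$S^3$. For $E$ their total genus is $b_1(E)$, by Alexander duality. Gluing them back gives $S^3$, so their $b_1(E)$ meridians normally generate $\pi_1(E)$. Summing over the components gives $w(\sK_J)\le b_1(\sK_J)$.
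\end{proof}

\begin{example}
Let $\sK$ be a flag triangulation of $S^3$ in which a full subcomplex is the connected sum of $n$ trefoils, and let $J$ be the set of the remaining vertices. Then $\sK_J$ is homotopy equivalent to the knot complement, whose group has rank at least $n+1$. For each $\bg$ with support $J$, Theorem~\ref{weight} uses one relation in place of at least $n+1$.
\end{example}

After abelianising the relations, the bound $M^-$ is attained for every~$\sK$.

\begin{proposition}\label{relmod}
Let the $G_k$ be finite, and write $G(\sK)=F/R$ with $F$ free on the standard commutators. The least number of generators of the $\Z[G(\sK)]$-module $A=R/R'$ is~$M^-$.
\end{proposition}

\begin{proof}
Hopf's formula shows that $M^-$ generators are needed. Adding the vertices $\bg$ one at a time, as above, gives a finite filtration of $A$. The quotient corresponding to $\bg$ is generated, as a module, by a homomorphic image of $H_1(\sK_\bg)$. Split all the groups $H_1(\sK_\bg)$ into cyclic summands. Suppose that in total $b$ are infinite and $t_p$ have order a power of the prime $p$, so that $M^-=b+\max_pt_p$. Factor $A$ by lifts of the generators of the $b$ infinite summands. The quotient has finite exponent, and its $p$-primary component is generated by $t_p$ elements. Adding generators of different primary components together gives $\max_pt_p$ generators of the quotient.
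\end{proof}

\section{Two-dimensional classifying spaces}\label{secdim}
From now on we assume that
\begin{equation}\label{hyp}
  \dim\sK\le2\quad\text{and}\quad H^2(\sK;\Z)=0.
\end{equation}
Every subcomplex of $\sK$ then has $H^2=0$, so its $H_2$ vanishes and its $H_1$ is free. For two-dimensional $\sK$, the second condition is equivalent to $\mathop{\mathrm{vcd}}\RC_\sK\le2$, see~\cite[\S8.5]{dav}. It is therefore necessary in the next theorem.

\begin{theorem}\label{virtual}
Let $\sK$ be a flag complex satisfying~\eqref{hyp}.
\begin{itemize}
\item[(a)] Let $n$ be the number of triangles of $\sK$, and let $q\ge n/32$ be a positive integer. Then the kernel of $\RC'_\sK\to H_1(\RC'_\sK;\Z/q)$ has a finite classifying space of dimension at most~$2$.
\item[(b)] Suppose that $\sK$ collapses to a graph after deleting at most eight open triangles. Then every torsion-free subgroup of $\RC_\sK$ has a classifying space of dimension at most $2$, which is finite if the subgroup has finite index.
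\end{itemize}
\end{theorem}

Bestvina~\cite{bes} lowers the dimension of $\Sigma$ by replacing the cone over a link with a contractible complex of smaller dimension containing that link. For two-dimensional links this can be impossible~\cite{bln}. We instead \emph{map} the link to a disc. Each vertex then disposes of only one $3$-cell, but we shall see that there are enough vertices.

An open $2$-cell $s$ of a $3$-dimensional complex is a \emph{free face} of a $3$-cell $Q$ if the attaching map of $Q$ is a homeomorphism over $s$ and those of the other $3$-cells miss~$s$. Removing $s$ and $Q$ is then a deformation retraction, and any family of such pairs with distinct $Q$ can be removed at once. A \emph{collapse} is a finite sequence of these steps.

\begin{lemma}\label{puncture}
Let $X$ be a $3$-dimensional complex whose closed cells are simple convex polytopes, and let $\mathcal Q$ be a set of $3$-cells. Suppose that
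\begin{itemize}
\item[(i)] each $Q\in\mathcal Q$ has a vertex $x_Q$ whose link $L_Q$ is a finite simplicial complex with $H^2(L_Q;\Z)=0$, and the vertices $x_Q$ are pairwise distinct;
\item[(ii)] after deleting the open cells of $\mathcal Q$, the complex collapses to a two-dimensional subcomplex~$X_0$.
\end{itemize}
Then $X$ is homotopy equivalent to a two-dimensional complex~$Y$.

More precisely, choose integer $1$-cochains $e_Q$ on $L_Q$ such that $\delta e_Q$ equals $1$ on the triangle $\sigma_Q$ corresponding to $Q$, and $0$ on the other triangles. To obtain $Y$ from $X_0$, add a loop $a_Q$ at each $x_Q$. Then insert $a_Q^{e_Q(\varepsilon)}$ in the boundary of each $2$-cell containing $x_Q$, where $\varepsilon$ is the oriented edge of $L_Q$ given by its corner. The equivalence $Y\to X$ contracts the loops $a_Q$ and is the identity on the $1$-skeleton of~$X$.
\end{lemma}

\begin{proof}
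The cochains $e_Q$ exist by~(i). Let $D_Q$ be a disc with one vertex and boundary loop $a_Q$. We define a map $f_Q\colon L_Q\to D_Q$. Send every vertex to the vertex of $D_Q$, and every oriented edge $\varepsilon$ to the loop $a_Q^{e_Q(\varepsilon)}$. The boundary of a triangle other than $\sigma_Q$ is mapped to $\partial D_Q$ with degree $0$, so we can map the whole triangle to~$\partial D_Q$. The boundary of $\sigma_Q$ is mapped with degree $1$. So we can map a collar of this boundary to $\partial D_Q$, and the remaining open disc homeomorphically onto the interior of~$D_Q$.

Remove from $X$ small disjoint open conical neighbourhoods of the vertices $x_Q$. Glue each resulting boundary $L_Q$ to $D_Q$ by the map $f_Q$, and call the result $X^+$. It is a cell complex: its cells are those of the discs and the truncated cells of $X$ other than the~$x_Q$. The discs are disjoint contractible subcomplexes, and contracting each of them to a point gives back~$X$. Hence $X^+\to X$ is a homotopy equivalence.

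The $3$-cells of $X^+$ meet $D_Q$ only through their corners at $x_Q$, and only the corner $\sigma_Q$ meets the interior of $D_Q$. This interior is therefore a free face of $Q$. Remove all these pairs. The remaining $2$-cells and $3$-cells are those of $X$ outside $\mathcal Q$. Each such $3$-cell covers its faces homeomorphically and misses all other open $2$-cells. So the collapse in~(ii) can be repeated step by step, and it ends with~$Y$.
\end{proof}

\begin{definition}
A \emph{peeling} of $\sK$ is a partition of its set of triangles into parts $C_1,\ldots,C_r$, each declared to be a flap or a sheet, with the following properties. Put $C_{\ge s}=C_s\cup\cdots\cup C_r$.
\begin{itemize}
\item A \emph{flap} $C_s$ is a single triangle with an edge lying in no other triangle of~$C_{\ge s}$.
\item Call an edge a \emph{hinge} of $C_s$ if it lies in exactly two triangles of $C_{\ge s}$, both belonging to~$C_s$. In a \emph{sheet} $C_s$, any two triangles are joined by a chain in which consecutive triangles share a hinge. A sheet may be a single triangle.
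\end{itemize}
\end{definition}

Fix a peeling and a torsion-free subgroup $H\subset W=\RC_\sK$. Let $V(C)$ be the set of vertices of the triangles in a sheet~$C$. A \emph{block} is a pair $(C,O)$, where $O$ is an orbit of $W_{V(C)}$ on $H\backslash W$. The \emph{graph} of the block has as nodes the cubes of $H\backslash\Sigma$ with type in $C$ and vertices in $O$. Its edges are their faces whose types are hinges of $C$; each such square joins two of these cubes.

This graph is connected. Indeed, the cubes of the block at one vertex $x\in O$ are joined by chains, and for $k\in V(C)$ the vertices $x$ and $xg_k$ lie in a common cube of the block.

\begin{proposition}\label{blocks}
Suppose that the orbits in the blocks have bounded size. Suppose also that in each block $(C,O)$ we are given a subset $O'\subset O$ with at least $n_C$ elements, where
\[
  \sum_{\text{sheets }C}\frac1{n_C}\le1.
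\]
Then $X=H\backslash\Sigma$ satisfies the hypotheses of Lemma~\ref{puncture}, with one cube $Q$ in each block and $x_Q\in O'$. The squares removed in collapsing a block can be taken to be the edges of any spanning tree of its graph.
\end{proposition}

\begin{proof}
Let every block spread a unit mass evenly over its set $O'$. A vertex lies in one orbit for each sheet, so it receives mass at most~$1$. Hence the sets $O'$ of any $k$ blocks contain at least $k$ vertices together. By Hall's theorem, which holds for arbitrary families of finite sets~\cite{hall}, the sets $O'$ have pairwise distinct representatives. In each block choose a cube $Q$ containing the representative, and call the latter~$x_Q$. All links equal $\sK$, so (i) holds.

Delete the chosen cubes. We collapse the cubes with types in $C_1,C_2,\ldots$ in turn. If $C_s$ is a flap, every cube of that type has a free face, by Example~\ref{exdavis}. If $C_s$ is a sheet, a square whose type is a hinge lies in no remaining cube except the two that it joins in a block. Root the spanning tree of each block at the deleted cube. Once the parent of a cube has gone, the square between them is a free face. So the block collapses from the root outwards, and (ii) holds.
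\end{proof}

\begin{proof}[Proof of Theorem~\ref{virtual}]
(a) Any nonempty set $C$ of triangles of $\sK$ has an edge lying in only one or two of them. Otherwise these triangles would have at most $|C|$ edges in total. The $1$-cycles on these edges would form a group of rank less than $|C|$, so $C$ would support a nonzero $2$-cycle, contrary to $H_2(\sK)=0$.

Applying this repeatedly, we obtain a peeling in which every sheet consists of two triangles $\{a,b,c\}$ and $\{a,b,d\}$. There are at most $n/2$ sheets. The vertices $c$ and $d$ are not adjacent, because $\sK$ is flag and has no $3$-simplices. Thus $(g_c,g_d)$ or its inverse is a standard commutator, and so belongs to a basis of $H_1(\RC'_\sK)\cong\Z^N$.

Let $H$ be the kernel in the statement. It is normal of finite index in $W$, and $(g_c,g_d)$ has order $q$ in $W/H$. The image of $W_{\{a,b,c,d\}}$ in $W/H$ maps onto $(\Z/2)^4$ with this element in the kernel. So all orbits of $W_{\{a,b,c,d\}}$ have at least $16q$ elements. Since $(n/2)/(16q)\le1$, Proposition~\ref{blocks} applies with $O'=O$, and Lemma~\ref{puncture} finishes the proof.

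(b) Take each deleted triangle as a sheet, followed by the other triangles as flaps in the order of the collapse. For any torsion-free $H$ every orbit in a block has exactly eight elements, and there are at most eight sheets. Apply Proposition~\ref{blocks} and Lemma~\ref{puncture}.
\end{proof}

\begin{example}
The $2$-skeleton of the Poincar\'e dodecahedral space consists of six pentagons. It is acyclic, and its fundamental group has order~$120$. Any flag triangulation $\sK$ of it collapses to a graph after deleting a triangle from each pentagon. Hence every torsion-free subgroup of $\RC_\sK$ has geometric dimension at most~$2$. By~\cite{bln}, the group $\RC_\sK$ itself has no two-dimensional classifying space for proper actions.
\end{example}

\begin{remark}
Let $W$ be any finitely generated Coxeter group whose nerve $\sK$ satisfies~\eqref{hyp}; here $\sK$ need not be flag. The description of $H\backslash\Sigma$ in Example~\ref{exdavis} holds with simple polytopes in place of cubes~\cite[\S7.3]{dav}, and Proposition~\ref{blocks} uses nothing else. The peeling in the proof of~(a) still exists. Each group $W_{\{a,b,c,d\}}$ is infinite, since the nerve has no $3$-simplices. As $W$ is residually finite and virtually torsion-free, it has a torsion-free normal subgroup $H$ of finite index such that all these groups have images of order at least $n/2$ in~$W/H$. Then $H$ has a finite classifying space of dimension at most~$2$.
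\end{remark}

\section{A minimal presentation for the commutator subgroup of a right-angled Coxeter group}\label{secmin}
We say that $\sK$ \emph{subdivides} a finite two-dimensional cell complex $P$ if $|\sK|=P$ and the $1$-skeleton of $P$ is a subcomplex of~$\sK$. Let $v_c$ be the number of vertices of $\sK$ in the open $2$-cell $c$ of~$P$.

\begin{theorem}\label{minimal}
Let $\sK$ be a flag complex subdividing $P$, where $H^2(P;\Z)=0$, and suppose that
\begin{equation}\label{kraft}
  \sum_c2^{-v_c}\le1.
\end{equation}
Then $\RC'_\sK$ has a presentation on the standard commutators with exactly
\[
  M^-=\sum_{J\subset[m]}b_1(\sK_J)
\]
relations. Its presentation complex is aspherical, and no presentation of $\RC'_\sK$ has fewer generators or fewer relations.
\end{theorem}

\begin{proof}
The vertices of $X=\rk$ are the subsets $J\subset[m]$. For $I\in\sK_J$, let $(I,J)$ be the cube of type $I$ with largest vertex~$J$.

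Call an edge of $\sK$ \emph{inner} if its interior lies in an open $2$-cell $c$. It then lies in exactly two triangles, and any two triangles of $c$ are joined by a chain across inner edges. So the $2$-cells of $P$, in any order, are the sheets of a peeling. The blocks of $c$ correspond to the sets $J\supset V(c)$, the orbit being $O=\{J\setminus U\colon U\subset V(c)\}$. Let $O'$ consist of the $2^{v_c}$ sets $J\setminus U$ for which $U$ lies in the open cell~$c$. By~\eqref{kraft}, Proposition~\ref{blocks} applies.

\smallskip
\emph{The spanning trees.} Fix $c$ and any $J\subset[m]$. List the triangles of $c$ lying in $\sK_J$ as $\tau_1,\tau_2,\ldots$, so that each $\tau_i$ shares an inner edge $\varepsilon_i$ with a triangle $\tau'_i$ which either precedes it or is not in $\sK_J$. The only exception is $\tau_1$ when $V(c)\subset J$. Such a list exists because the triangles of $c$ are joined by chains.

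The square $(\varepsilon_i,J)$ leads from the cube $(\tau_i,J)$ to $(\tau'_i,J\cup\tau'_i)$. This cube either has a larger top vertex, or has the same one and comes earlier in the list. Following these squares we never return to a cube, and exactly one cube in each block has no outgoing square. So the squares form a spanning tree in each block. Let $Y\simeq\rk$ be the complex given by Lemma~\ref{puncture} for these trees.

Let $\Gamma_J$ be the $1$-skeleton of $\sK_J$ with the edges $\varepsilon_i$ removed, for all~$c$. It has the same components as $\sK_J$. Indeed, the ends of $\varepsilon_i$ are joined by the other two sides of $\tau_i$. Each of these either lies in $\Gamma_J$ or equals $\varepsilon_h$ with $h>i$, and we conclude by descending induction on~$i$.

\smallskip
\emph{The presentation.} Order the subsets $J$ linearly, extending inclusion, and build $Y$ in this order from the vertex~$\varnothing$. At step $J$ we add the vertex $J$, the edges $(\{i\},J)$, the squares $(\varepsilon,J)$ with $\varepsilon\in\Gamma_J$, and the loop $a_Q$ if $J=x_Q$. This attaches a double mapping cylinder as in Lemma~\ref{attach}, with $L=\Gamma_J$. If $J=x_Q$, then $B$ is the circle $a_Q$ and $f$ is given by the cochain~$e_Q$. Otherwise $B$ is a point.

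Suppose that $J=x_Q$ and that $Q$ belongs to a block of $c$. The frontier of $c$ is a connected graph without inner edges. Its vertices lie in $J$ by the choice of $O'$, so it is contained in~$\Gamma_J$. Orient the triangles of $c$ coherently, and let $z$ be the boundary of their sum. Then $z$ is a cycle in the frontier, and $e_Q(z)=\pm1$ because $\sigma_Q$ is a triangle of~$c$. Hence the hypothesis of Lemma~\ref{attach}\,(b) holds.

As in the proof of Theorem~\ref{weight}, the standard commutators with support $J$ can serve as the loops $\gamma_\alpha$. They are loops in the $1$-skeleton of $X$, on which $Y\to X$ is the identity. We obtain a presentation of $\RC'_\sK$ on the $N$ standard commutators with
\[
  M=\sum_Jb_1(\Gamma_J)-|\mathcal Q|
\]
relations. Step $J$ changes the Euler characteristic by $\chi(B)-\chi(\Gamma_J)$, which is the number of new relations minus the number of new generators. So $\chi(Y)=1-N+M$. On the other hand, $\chi(Y)=\chi(\rk)=1-N+M^-$ by Theorem~\ref{model} and~\eqref{hyp}. Thus $M=M^-$, and minimality follows from~\eqref{lower}.

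\smallskip
\emph{Asphericity.} Let $Y'$ be the presentation complex, and let $\Lambda=\Z[\RC'_\sK]$. The complex $Y$ is aspherical and $\chi(Y')=\chi(Y)$. Schanuel's lemma, applied to the chain complexes of the universal covers, gives $\pi_2(Y')\oplus\Lambda^k\cong\Lambda^k$ for some~$k$. By Kaplansky's theorem (see~\cite{mon}), a surjective endomorphism of a finitely generated free module over an integral group ring is injective. Hence $\pi_2(Y')=0$.
\end{proof}

\begin{example}\

\textbf{1.} If $P$ has $t$ two-dimensional cells, then \eqref{kraft} holds as soon as each of them contains at least $\log_2t$ vertices in its interior. So the theorem covers all sufficiently fine flag subdivisions of an acyclic $2$-complex, whatever its fundamental group.

\textbf{2.} Let $P$ be the complex of the presentation $\langle x,y\mid x^2=y^3=(xy^{-1})^5\rangle$ of the binary icosahedral group. It is acyclic and has two $2$-cells, so one vertex inside each of them is enough. For such $\sK$ the set $J=[m]$ contributes two relations in~\cite{vyl}, one in Theorem~\ref{weight}, and none to the count in Theorem~\ref{minimal}.
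\end{example}

\section{Extension to graph products}\label{secgp}

\begin{theorem}\label{graphprod}
Let $\sK$ be a flag complex subdividing a complex $P$ with $t$ two-dimensional cells and $H^2(P;\Z)=0$. Let $q\ge2$, and suppose that every open $2$-cell contains at least $(t-1)q^{q^{q-1}}$ vertices $k$ with $|G_k|\le q$. The other groups $G_k$ may be arbitrary. Then $G(\sK)$ has a two-dimensional classifying space.

If all $G_k$ are finite, this space can be taken finite. The minimum over all presentations of $G(\sK)$ of the number of relations minus the number of generators is then $M^--N$.
\end{theorem}

\begin{proof}
We replace Hall's theorem by a hat guessing strategy of Butler, Hajiaghayi, Kleinberg and Leighton~\cite{hats}, which we recall. Identify each $G_k$ of order at most $q$ with a subset of $[q]$. For every unordered pair of $2$-cells $c,d$ choose a set $A$ of $q-1$ such vertices in $c$, and a set $B$ of $q^{q^{q-1}}$ such vertices in $d$. Make all the chosen sets disjoint. Index the functions $\beta_k\colon[q]^A\to[q]$ by $k\in B$.

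Given $\bg\in\prod G_k$, each vertex $k\in A\cup B$ guesses the coordinate $g_k$. A vertex $k\in B$ guesses $\beta_k(\bg|_A)$. The set
\[
  E=\{y\in[q]^A\colon\beta_k(y)\ne g_k\text{ for all }k\in B\}
\]
depends only on $\bg|_B$. It has fewer than $q$ elements, since otherwise some $\beta_k$ would map it onto~$[q]$. Order $E$ lexicographically. The $r$th vertex of $A$ guesses its own coordinate in the $r$th element of $E$, or guesses $1$ if there is no such element. If all guesses in $B$ are wrong, then $\bg|_A\in E$ and some guess in $A$ is right.

Let $\nu_c(\bg)$ be the number of right guesses made in the cell $c$. We have arranged two things. For each $\bg$, at most one cell has $\nu_c(\bg)=0$. The guesses made in $c$ do not depend on the coordinates at the vertices in the open cell~$c$.

Now let $T_k$ be the cone over $G_k$ with a new apex $*$, and let $X=(\bT,\bG)^\sK$. The link of every vertex $\bg\in\prod G_k$ is $\sK$. The $3$-cubes are
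\[
  (\tau,\bg)=\prod_{k\in\tau}[g_k,*]\times\prod_{k\notin\tau}\{g_k\},
\]
where $\tau$ is a triangle. The face of $(\tau,\bg)$ at $\bg$ corresponding to an edge $\varepsilon\subset\tau$ lies only in the cubes $(\tau',\bg)$ with $\tau'\supset\varepsilon$. The face on which the $k$th coordinate equals $*$ lies only in the cubes $(\tau,\bg')$ with $g'_l=g_l$ for $l\ne k$.

Whenever $\nu_c(\bg)=0$, delete one cube $Q=(\tau,\bg)$ with $\tau$ in $c$, and put $x_Q=\bg$. These vertices are distinct. For each $c$ we collapse the cubes $(\tau,\bg)$ with $\tau$ in $c$, by induction on $\nu_c(\bg)\le m$. For a given $\bg$ it is enough to remove one of them, as the others then collapse across inner edges. For $\nu_c(\bg)=0$ one has been deleted. Otherwise choose a vertex $k$ in $c$ with a right guess, and a triangle $\tau\ni k$. Every $\bg'\ne\bg$ differing from $\bg$ only at $k$ has $\nu_c(\bg')=\nu_c(\bg)-1$, so $(\tau,\bg')$ has already gone. The face of $(\tau,\bg)$ with $k$th coordinate $*$ is therefore free.

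Lemma~\ref{puncture} now gives a two-dimensional complex $Y\simeq X$. If the $G_k$ are finite, then $Y$ is finite and $\chi(Y)=1-N+M^-$. Contracting a maximal tree gives a presentation attaining the middle bound in~\eqref{lower}.
\end{proof}

\begin{remark}
We do not know whether condition~\eqref{kraft} can be dropped from Theorem~\ref{minimal}. Theorem~\ref{graphprod} needs finite vertex groups, so it does not decide whether $\RA'_\sK$ has a two-dimensional classifying space when $\sK$ is an acyclic $2$-complex that is not simply connected. For general $\sK$ and finite $G_k$, we do not know whether $M^-$ relations always suffice. By Proposition~\ref{relmod}, a counterexample would be a torsion-free group with a relation gap; the groups with a relation gap found in~\cite{bbmn} have torsion.
\end{remark}

\begin{thebibliography}{99}

\bibitem{bbcg} A.~Bahri, M.~Bendersky, F.~R.~Cohen and S.~Gitler. \emph{The polyhedral product functor: a method of decomposition for moment-angle complexes, arrangements and related spaces}. Adv. Math. 225 (2010), 1634--1668.

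\bibitem{bbmn} L.~Bartholdi, M.~R.~Bridson, R.~Mikhailov and J.~Nicholson. \emph{Two-generator presentations with a relation gap}. arXiv:2610.23637.

\bibitem{bes} M.~Bestvina. \emph{The virtual cohomological dimension of Coxeter groups}. In: Geometric Group Theory, Vol.~1, London Math. Soc. Lecture Note Ser. 181, Cambridge Univ. Press, 1993, 19--23.

\bibitem{bb} M.~Bestvina and N.~Brady. \emph{Morse theory and finiteness properties of groups}. Invent. Math. 129 (1997), 445--470.

\bibitem{bln} N.~Brady, I.~J.~Leary and B.~E.~A.~Nucinkis. \emph{On algebraic and geometric dimensions for groups with torsion}. J.~London Math. Soc. (2) 64 (2001), 489--500.

\bibitem{hats} S.~Butler, M.~T.~Hajiaghayi, R.~D.~Kleinberg and T.~Leighton. \emph{Hat guessing games}. SIAM J. Discrete Math. 22 (2008), 592--605.

\bibitem{cri} J.~Crisp. \emph{On the CAT(0) dimension of 2-dimensional Bestvina--Brady groups}. Algebr. Geom. Topol. 2 (2002), 921--936.

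\bibitem{dav} M.~W.~Davis. \emph{The Geometry and Topology of Coxeter Groups}. Princeton Univ. Press, 2008.

\bibitem{fox} R.~H.~Fox. \emph{On the imbedding of polyhedra in 3-space}. Ann. of Math. (2) 49 (1948), 462--470.

\bibitem{hall} M.~Hall, Jr. \emph{Distinct representatives of subsets}. Bull. Amer. Math. Soc. 54 (1948), 922--926.

\bibitem{mon} M.~S.~Montgomery. \emph{Left and right inverses in group algebras}. Bull. Amer. Math. Soc. 75 (1969), 539--540.

\bibitem{oai} OpenAI. \emph{A finitely generated counterexample to the Eilenberg--Ganea conjecture}. Preprint, September 2026, github.com/openai/math.

\bibitem{pv16} T.~Panov and Ya.~Veryovkin. \emph{Polyhedral products and commutator subgroups of right-angled Artin and Coxeter groups}. Sb. Math. 207 (2016), 1582--1600; arXiv:1603.06902.

\bibitem{pv19} T.~Panov and Ya.~Veryovkin. \emph{On the commutator subgroup of a right-angled Artin group}. J.~Algebra 521 (2019), 284--298; arXiv:1702.00446.

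\bibitem{vyl} F.~Vylegzhanin. \emph{Cartesian subgroups in graph products of groups}. arXiv:2412.19764.

\end{thebibliography}

\end{document}
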